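\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{\textbf{On the Failure of the Half-Space Liouville Theorem for Supercritical Lane--Emden and Polyharmonic Equations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize
\noindent{\bf Abstract.}
The Dirichlet problem for $-\Delta u=u^p$ in a half-space has long been expected to have no positive solution for any $p>1$. This is known for solutions which are bounded on finite strips. We show that it is false in general. In every dimension $n\ge6$ there is a positive classical solution, of polynomial growth, for all $p$ in an open interval with left endpoint $\frac{n+1}{n-3}$. The analogous statement holds for $\Delta^2$, and for every $(-\Delta)^m$ with $n\ge 2m+4$, under the Navier boundary condition. More generally, we find positive solutions in every cylinder $\R^2\times D$. They concentrate along infinitely many coaxial circles. As a consequence, the monotonicity and symmetry theorems for half-spaces and slabs do not extend from globally to locally Lipschitz nonlinearities.
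\par}

\section{Introduction and Results}

We study the problem
$$
(P)\qquad\left\{\begin{array}{ll}
(-\Delta)^m u=u^p,\quad u>0&\mbox{in }\Omega,\\
u=\Delta u=\dots=\Delta^{m-1}u=0&\mbox{on }\partial\Omega,
\end{array}\right.
$$
where $m\ge1$, $p>1$, and $\Omega$ is a smooth unbounded domain of $\R^n$. The main example is the half-space $\R^n_+=\{x_n>0\}$. Solutions are always classical, that is, of class $C^{2m}$ up to the boundary. We write $p^*(k)=\frac{k+2m}{k-2m}$ for the critical exponent in dimension $k>2m$.

The half-space problem is one of the two limit problems of the blow-up method, the other being the equation in $\R^n$. For $m=1$, Gidas and Spruck \cite{GS} proved that it has no solution when $p\le p^*(n)$. The absence of a critical exponent was then established step by step for bounded solutions. Dancer \cite{Da} reached $p<p^*(n-1)=\frac{n+1}{n-3}$, Farina \cite{Fa} reached the Joseph--Lundgren exponent in dimension $n-1$, and Chen, Lin and Zou \cite{CLZ} treated all $p>1$. Dupaigne, Sirakov and Souplet \cite{DSS} excluded, for all $p>1$, the solutions which are monotone in $x_n$, and hence those which are bounded on every strip $\{0<x_n<L\}$. Solutions which are stable outside a compact set were excluded in \cite{DFP}. For nonexistence results when $m\ge2$, see \cite{Si,CFL}. In the whole space, no condition at infinity is needed in the recent proofs of the Lane--Emden conjecture \cite{OA,Le}, nor in the classification on the critical hyperbola \cite{GHPY}.

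To our knowledge, the question left by these works has remained open: is it true that $(P)$ has no solution at all in $\R^n_+$, whatever $p$ is? We show that the answer is negative.

Our starting point is the work of Ben Ayed and El Mehdi \cite{BE} on the case $m=2$ in bounded domains. They construct solutions made of one bubble when $p$ is slightly subcritical, and prove that there are none when $p$ is slightly supercritical. In the second case the exponent and the boundary act on the scale of the bubble in the same direction. Other bubbles act in the opposite direction, as del Pino, Felmer and Musso \cite{DFM} showed for $m=1$, but something must then keep the bubbles apart. In \cite{DFM} this is done by a hole in the domain. We use instead infinitely many bubbles, in one dimension less, each of which is held in place by the following ones.

To state the results, write $X=(x,y)\in\R^2\times\R^{n-2}$ and $\theta=\frac{2m}{p-1}$. If $B$ is a ball, $\frac12B$ is the concentric ball of half its radius.

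\begin{thm}\label{t:1}
Let $m\ge1$ and $n\ge2m+4$. There is $\bar p(n,m)>p^*(n-1)$ with the following property. Let $p^*(n-1)<p<\bar p(n,m)$, let $D\subset\R^{n-2}$ be any smooth domain, bounded or not, and let $B\subset D$ be a ball. Then $(P)$ has a solution $u=u(|x|,y)$ in $\Omega=\R^2\times D$.

Moreover, there are circles $S_j=\{|x|=r_j,\ y=h_j\}$, with $r_j\uparrow\infty$ and $h_j\in\frac12B$, positive numbers $\mu_j\to0$ and a constant $C$ such that $\mu_j\ge C^{-1}(1+r_j)^{-C}$ and
\begin{equation}\label{e:main}
u\ge C^{-1}\mu_j^{-\theta}\ \mbox{ on }S_j,\qquad
u\le C\sup_j\big(\mu_j+\dist(\cdot,S_j)\big)^{-\theta}\ \mbox{ in }\Omega .
\end{equation}
\end{thm}

\begin{rem}
In the variables $(|x|,y)\in\R^{n-1}$ the exponent is slightly supercritical, and $u$ is a chain of bubbles. Each circle tends to shrink, which acts on its bubble as a weight directed towards the axis, while neighbouring bubbles attract each other. The chain therefore hangs from infinity. Its tension increases with $j$, so its links become shorter and its bubbles higher. The tension increases so fast that the boundary can deflect the chain only by a bounded amount.
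\end{rem}

The answer to the question above follows.

\begin{thm}\label{t:2}
Let $m\ge1$, let $k$ be an integer with $2m+3\le k\le n-1$, and let $p^*(k)<p<\bar p(k+1,m)$. Then $(P)$ has a solution in $\R^n_+$. It has at most polynomial growth and tends to zero uniformly as $x_n\to\infty$.

In particular, the problem $-\Delta u=u^p$ in $\R^n_+$, $u=0$ on $\partial\R^n_+$, has a positive solution if $n\ge6$ and $p$ is slightly larger than $\frac{n+1}{n-3}$. The Navier problem for $\Delta^2u=u^p$ has one if $n\ge8$ and $p$ is slightly larger than $\frac{n+3}{n-5}$.
\end{thm}

Thus boundedness on strips cannot be removed from the theorem of \cite{DSS}. We do not decide what happens in lower dimensions or for the other supercritical exponents, in particular for $p^*(n)<p\le p^*(n-1)$.

The last result concerns the method of moving planes. Let $f$ be globally Lipschitz with $f(0)\ge0$. Berestycki, Caffarelli and Nirenberg \cite{BCN} proved that positive solutions of $-\Delta u=f(u)$ with zero boundary values are increasing in a half-space and symmetric in a slab, with no growth assumption. In the plane it is enough that $f$ be locally Lipschitz, see \cite{FS}. By Theorem \ref{t:2}, this is not enough for monotonicity when $n\ge6$. Nor is it enough for symmetry.

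\begin{thm}\label{t:3}
Let $m,n,p$ be as in Theorem \ref{t:1}. In the slab $\R^{n-1}\times(-1,1)$, and in the product of $\R^2$ with the unit ball of $\R^{n-2}$, problem $(P)$ has solutions which are not even in $x_n$.
\end{thm}

The proof uses the finite-dimensional reduction of \cite{Re,DFM}. Concentration along curves and spheres near the higher critical exponents appears in \cite{DMP,WY,ACP}. Weighted supremum norms which are uniform in the number of bubbles come from \cite{WY,LWX}, and half-lines of subcritical spikes were built in \cite{Ma}. The use of force and torque balances is modelled on the theory of constant mean curvature surfaces \cite{KKS}. The points specific to this paper are the hanging chain, the a priori bounds for its equilibrium equations (Proposition \ref{p:chain}), and the control of its deflection (Proposition \ref{p:finite}). Theorem \ref{t:1} is proved in Section 2. Theorems \ref{t:2} and \ref{t:3} are deduced from it in Sections 3 and 4.

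\section{Proof of Theorem \ref{t:1}}

Throughout this section,
$$
k=n-1,\qquad \gamma=k-2m\ge3,\qquad p_0=p^*(k).
$$
We shall construct chains of $M$ bubbles which solve the equation everywhere except near the last bubble, with estimates independent of $M$, and then let $M\to\infty$. The positive constants $c,C$, and those implied by $\approx$ and $O(\cdot)$, depend only on $n$ and $m$.

We begin with the finite-dimensional system which governs the chain. Let $M\ge3$, $\alpha\in(0,\infty)^{M-1}$ and $\nu\in(0,\infty)^M$. Put $t_1=0$, $t_{j+1}=t_j+\alpha_j$, $t_{il}=|t_i-t_l|$ and
$$
\Lambda_j=\nu_j^{\gamma/2},\qquad I_{il}=\frac{\Lambda_i\Lambda_l}{t_{il}^{\gamma}},\qquad
A_j=\sum_{l\ne j}I_{jl}-1\ \ (j\le M),\qquad B_j=\frac1j\sum_{i\le j<l}\frac{I_{il}}{t_{il}}-1\ \ (j<M).
$$

\begin{pro}\label{p:chain}
There is $K>1$, depending only on $\gamma$, such that if all the $|A_j|$ and $|B_j|$ are at most $1/10$, then $(\alpha,\nu)$ lies in the interior of the box
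$$
Q=\{K^{-1}\le j\alpha_j\le K,\ \ K^{-1}\le j\nu_j\le K\ \mbox{ for all }j\}.
$$
Moreover, the Brouwer degree of $(A,B)$ on $Q$ with respect to $0$ is $\pm1$.
\end{pro}

\begin{proof}
If $\mathcal J$ is a set of indices whose $t_l$ lie in an interval of length $L$, then
\begin{equation}\label{e:pack}
\sum_{l\in\mathcal J}\Lambda_l-\max_{l\in\mathcal J}\Lambda_l\le CL^{\gamma/2}.
\end{equation}
Indeed, for $i\ge2$, two of the $i$ largest $\Lambda_l$ are located at distance at most $L/(i-1)$. Their interaction is at most $1.1$, so the $i$-th largest is at most $C(L/(i-1))^{\gamma/2}$. These bounds are summable since $\gamma>2$.

\emph{Upper bound for $\alpha_j$.} Consider the pairs $i\le j<l$ with $L\le t_{il}<2L$. All their points lie within $2L$ of $t_j$. The pairs containing the index with the largest $\Lambda$ contribute at most $1.1$ to $\sum I_{il}$, and by \eqref{e:pack} the others contribute at most $C$. Summing over $L=\alpha_j,2\alpha_j,4\alpha_j,\dots$ gives $0.9j\le C/\alpha_j$.

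\emph{Upper bound for $\nu_l$.} The bounds on $B_{j-1}$ and $B_j$ give $\sum_{l\neq j}I_{jl}/t_{jl}\le2.2j$. Hence
\begin{equation}\label{e:near}
\sum_{l:\,0<t_{jl}\le\ell_j}I_{jl}\le0.1,\qquad\mbox{where }\ell_j=\frac1{22j}.
\end{equation}
Fix $l$ and let $0<|i-l|\le2$. There are at least two such indices $i$. We have $t_{il}\le C/l\le C\ell_i$, so $I_{il}\le1.1$ gives $\Lambda_i/\Lambda_l\le C(l\nu_l)^{-\gamma}$. If $l'\ne l$ and $t_{il'}>\ell_i$, then $t_{ll'}\le Ct_{il'}$, and therefore $I_{il'}\le C(l\nu_l)^{-\gamma}I_{ll'}$. If $l\nu_l$ is large, these terms add up to at most $0.1$, and \eqref{e:near} forces $I_{il}\ge0.7$. This cannot hold for two values of $i$. Thus $\nu_l\le C_1/l$.

\emph{Lower bounds.} Fix $j$. Let $l_0$ be the largest index $l<j$ with $t_{lj}>\ell_j$ and $\nu_l\ge11C_1t_{lj}$, if there is one. The bounds on $B_{l_0}$ and $A_{l_0}$ give
$$
I_{l_0j}\le1.1\,l_0t_{l_0j}\le0.1,\qquad
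\sum_{l<l_0}\Lambda_lt_{lj}^{-\gamma}\le\frac{1.1}{\Lambda_{l_0}}\le C\ell_j^{-\gamma/2}.
$$
All the remaining indices with $t_{lj}>\ell_j$ satisfy $\nu_l\le Ct_{lj}$; for $l>j$ this is because $\nu_l\le C_1/j$. By \eqref{e:pack} and a dyadic decomposition, they also contribute at most $C\ell_j^{-\gamma/2}$ to $\sum\Lambda_lt_{lj}^{-\gamma}$. With \eqref{e:near} we obtain $0.7\le C\Lambda_j\ell_j^{-\gamma/2}$, that is, $\nu_j\ge c/j$. Then $I_{j,j+1}\le1.1$ gives $\alpha_j\ge c/j$.

\emph{The degree.} In the variables $w=(\alpha,\log\Lambda)$ consider
$$
\Psi=\sum_{i<l}I_{il}+\gamma\sum_jj\alpha_j-\sum_j\log\Lambda_j
=\sum_{i<l}\Big(I_{il}-\frac{\log I_{il}+\gamma\log t_{il}}{M-1}\Big)+\gamma\sum_jj\alpha_j .
$$
Its partial derivatives are $-\gamma jB_j$ and $A_j$. It is convex, because each $\log I_{il}$ is. By the second expression, on a sublevel set all the $I_{il}$ and $t_{il}$ stay in a compact subset of $(0,\infty)$. So do the products $\Lambda_i\Lambda_l$ and, since $M\ge3$, the $\Lambda_i$. Hence $\Psi$ has a minimum point $w_0$, and all minimum points are interior to $Q$. On $\partial Q$ we have $\nabla\Psi(w)\cdot(w-w_0)\ge\Psi(w)-\Psi(w_0)>0$, so $\nabla\Psi$ has degree one.
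\end{proof}

On $Q$ we have $K^{-1}\log(l/i)\le t_{il}\le2K\log(l/i)$ for $i<l$. Therefore
\begin{equation}\label{e:decay}
t_{il}\approx\frac{l-i}l,\ \ I_{il}\approx(l-i)^{-\gamma}\ \mbox{ if }l<2i;\qquad
t_{il}\ge c,\ \ I_{il}\le C(il)^{-\gamma/2}\ \mbox{ if }l\ge2i .
\end{equation}
It follows that $A_j$ and $B_j$ are bounded on $Q$, and that the pairs of indices which differ by more than $J$ contribute $O(J^{-1/2})$ to them.

The slopes $\sigma_1,\dots,\sigma_{M-1}\in\R^{n-2}$ of the chain will be governed by the linear map
$$
(\mathcal T\sigma)_j=\frac1j\sum_{i\le j<l}\frac{I_{il}}{t_{il}}\,\sigma_{il},\qquad\mbox{where }\ \sigma_{il}=\frac1{t_{il}}\sum_{i\le s<l}\alpha_s\sigma_s .
$$

\begin{lem}\label{l:slope}
For $(\alpha,\nu)\in Q$, the matrix $\mathcal S={\rm diag}(j\alpha_j)\,\mathcal T$ is symmetric and positive definite, and $\max_j|\sigma_j|\le C\max_j|(\mathcal T\sigma)_j|$.
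\end{lem}

\begin{proof}
It is enough to consider scalar $\sigma_j$. For $s\le j$ we have
$\mathcal S_{js}=\mathcal S_{sj}=\alpha_j\alpha_s\sum_{i\le s,\,l>j}I_{il}t_{il}^{-2}$.
The associated quadratic form is $\sum_{i<l}I_{il}\sigma_{il}^2\ge\sum_jI_{j,j+1}\sigma_j^2\ge c\sum_j\sigma_j^2$. By \eqref{e:decay},
$$
0\le \mathcal S_{js}\le C(1+j-s)^{-\gamma}+Cj^{-\gamma/2}\le C(1+j-s)^{-3/2}.
$$
Jaffard's theorem \cite{Ja} states that if a matrix is invertible on $\ell^2(\mathbb Z)$ and its entries are $O((1+|j-s|)^{-a})$ with $a>1$, then the entries of its inverse satisfy a bound of the same form. In particular, the inverse is bounded on $\ell^\infty$. Applying this to the block diagonal matrix formed by an arbitrary sequence of matrices $\mathcal S$, we see that their inverses are uniformly bounded on $\ell^\infty$.
\end{proof}

We now turn these parameters into an approximate solution. All functions will be invariant under the rotations of $x$. We also regard them as functions of $z=(r,y)\in\R^k$, where $r=|x|$, so that $dX=2\pi r\,dz$. Let $\Gamma$ and $\Gamma_0$ be the fundamental solutions of $(-\Delta)^m$ in $\R^n$ and $\R^k$. They are multiples of $|X|^{-\gamma-1}$ and $|z|^{-\gamma}$, and $\int_\R\Gamma(z,s)\,ds=\Gamma_0(z)$. Let
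$$
U(Y)=c_0(1+|Y|^2)^{-\gamma/2},\qquad Z_0=\tfrac\gamma2U+Y\cdot\nabla U,\qquad Z_i=\partial_iU\quad(1\le i\le k),
$$
where $c_0$ is such that $U=\Gamma_0*U^{p_0}$ in $\R^k$. By \cite{BWW}, the solutions in $\dot H^m(\R^k)$ of $(-\Delta)^m\Phi=p_0U^{p_0-1}\Phi$ are the linear combinations of $Z_0,\dots,Z_k$. Put
$$
c_1=\int U^{p_0},\qquad c_2=\frac mk\int U^{p_0+1},\qquad
\e=\gamma-2\theta,\qquad \lambda=\Big(\frac{2c_2\,\e}{\gamma c_0c_1}\Big)^{1/\gamma},\qquad\la Y\ra=1+|Y|.
$$
Then $c_1\Gamma_0=c_0|z|^{-\gamma}$. For $p$ slightly larger than $p_0$ we have $\e\approx p-p_0$ and $\lambda^\theta\approx\lambda^{\gamma-\theta}\approx\sqrt\e$.

Let $(\alpha,\nu)\in Q$ and $|\sigma_j|\le\sigma_0$, where $\sigma_0\le1/2$ will be fixed later. From now on $\e$ is small, and $o(1)$ denotes a quantity which tends to zero with $\e$, \emph{uniformly in $M$, $j$, $D$ and $(\alpha,\nu,\sigma)$}. Define
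$$
r_j=e^{2\e t_j},\qquad h_1=0,\quad h_{j+1}=h_j+(r_{j+1}-r_j)\sigma_j,\qquad\xi_j=(r_j,h_j),
$$
$$
\mu_j=2\e\lambda r_j\nu_j,\qquad a_j=\e r_j/j,\qquad E_j=\mu_j^\e .
$$
Then $r_{j+1}-r_j\approx a_j\le \e$ and $\mu_j\approx\lambda a_j$. For $l\le j$ we have $1-o(1)\le E_l/E_j\le(1+o(1))(j/l)^\e$. Moreover,
\begin{equation}\label{e:sizes}
j^{2\e/K}\le r_j\le j^{1/8},\qquad cj^{-\e}\le E_j\le1,\qquad E_j\approx a_j^\e,\qquad\sum_{l\le j}E_l=(1+o(1))\,jE_j .
\end{equation}
For fixed $J$, and for $i<l$ both within $J$ of $j$,
\begin{equation}\label{e:close}
\xi_l-\xi_i=2\e r_jt_{il}\big((1,\sigma_{il})+o(1)\big),\qquad
\frac{(\mu_i\mu_l)^{\gamma/2}}{|\xi_l-\xi_i|^\gamma}=\lambda^\gamma I_{il}\big(1+O(\sigma_0^2)+o(1)\big).
\end{equation}
Since $j|\log(l/j)|\ge\log(1+|l-j|)$, we also have, for all $l$ and $j$,
\begin{equation}\label{e:far}
|r_l-r_j|\ge c\,a_j\min\{\e^{-1},\log(1+|l-j|)\}.
\end{equation}

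Let $h(r)$ be the piecewise affine function with $h(r_j)=h_j$, constant for $r\le r_1$ and for $r\ge r_M$. After a translation and a dilation we may assume that $B=B(0,3)$. We work in the dilated cylinder
$$
\Omega_R=\R^2\times RD,\qquad R=1+\max_j|h_j|,
$$
which contains $\{|y-h(r)|<3\}$. We shall prove at the end that $R$ stays bounded. Let $G$ be the $m$-th power of the Dirichlet Green operator of $-\Delta$ in $\Omega_R$. Its kernel is $\Gamma-H$, with $0\le H\le\Gamma$. Functions on $\Omega_R$ are extended by zero.

Put $d_j=|z-\xi_j|$, $Y_j=(z-\xi_j)/\mu_j$ and
$$
\varrho=\min_j(\mu_j+d_j),\qquad F=\varrho^{-\theta-2m},\qquad\|g\|=\sup_{\Omega_R}|g|/F .
$$
Let $s_0=0$, $s_j=(r_j+r_{j+1})/2$ for $1\le j<M$, and $s_M=\infty$. Let $N_j=\{d_j<c_*a_j\}$, where the constant $c_*$ is so small that $s_{j-1}<r_j\pm4c_*a_j<s_j$. On $N_j$ we have $\varrho=\mu_j\la Y_j\ra$ and $\la Y_j\ra\le C/\lambda$. Fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ for $|Y|\le1$ and to $0$ for $|Y|\ge2$, and set
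$$
T=\lambda^{-1+1/k},\qquad\chi_j=\chi(Y_j/T),\qquad f_j=\mu_j^{-\theta-2m}\chi_jU^{p_0}(Y_j),\qquad f^0=\sum_jf_j,\qquad W=Gf^0 .
$$
The support of $f_j$ has radius $2T\mu_j=o(a_j)$ in the variable $z$, and
\begin{equation}\label{e:mass}
\int f_j\,dz=(c_1+o(1))\mu_j^{\gamma-\theta}\le C\sqrt\e\int_{N_j}F\,dz .
\end{equation}

\begin{lem}\label{l:kernel}
$(a)$ Let $X\in\R^n$, and let $\phi$ be either $F$ or $\e^{-1/2}\sum_{l:\,X\notin N_l}f_l$. For $s\ge0$ and $i=0,1$,
$$
\int_{B(X,s)}\phi\le\frac{Cs^n}{(s+\varrho(X))^{\theta+2m}},\qquad
\int_{|X'-X|\ge s}\frac{\phi(X')\,dX'}{|X-X'|^{n-2m+i}}\le\frac C{(s+\varrho(X))^{\theta+i}} .
$$
In particular, $|Gg|\le C\|g\|\varrho^{-\theta}$.

$(b)$ If $|y-h(r)|\le2$, then $H(X,X')+|\nabla_XH(X,X')|\le C(1+|X-X'|)^{2m-n}$.

$(c)$ On invariant functions, $\Gamma*g(z)=\int\mathcal K(z,z')g(z')\,dz'$, where $0\le\mathcal K\le C|z-z'|^{-\gamma}$ and
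$$
\big|\nabla_z^i\big(\mathcal K(z,z')-\Gamma_0(z-z')\big)\big|\le C|z-z'|^{1-\gamma-i}\qquad(i=0,1,\ \ r\ge\tfrac12,\ \ |z-z'|\le\tfrac14).
$$
For $z\in N_j$, the same estimate holds for the corresponding kernel of $G$.
\end{lem}

\begin{proof}
$(a)$ Let $\phi=F$. The first bound is clear if $s\le\varrho(X)/2$. Otherwise use $\varrho\ge c|y-h(r)|$ and integrate first in $y$. This is possible because $\theta+2m\le n-5/2$, which is where $\gamma\ge3$ is needed.

Next let $X\notin N_l$. If $B(X,s)$ meets the support of $f_l$ at some value of the polar angle of $x$, then $s\ge ca_l$, so $B(X,Cs)$ contains the whole slice of $N_l$ at that angle. By \eqref{e:mass}, the second choice of $\phi$ satisfies $\int_{B(X,s)}\phi\le C\int_{B(X,Cs)}F$. In both cases, the second bound follows from the first by summing over dyadic annuli.

$(b)$ The function $H(\cdot,X')$ is polyharmonic in $B(X,1)\subset\Omega_R$. On $B(X,1/4)$ it is at most $C(1+|X-X'|)^{2m-n}$. If $|X-X'|\ge1/2$, this follows from $H\le\Gamma$. Otherwise it holds because $G$ is larger than the corresponding Green function of $B(X,1)$. Interior estimates give the gradient bound.

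$(c)$ The kernel $\mathcal K(z,z')$ is the integral of $\Gamma(X-\cdot)$ over a circle at distance $|z-z'|$ from $X$. This gives the first bound. If $\vartheta$ is the angle between $x$ and $x'$, then
\begin{equation}\label{e:angle}
|X-X'|^2=|z-z'|^2+2rr'(1-\cos\vartheta).
\end{equation}
Substitute $s=\sqrt{rr'}\,\vartheta$ in the integrals for $\mathcal K$ and $\nabla_z\mathcal K$. The second bound then follows from $2rr'(1-\cos\vartheta)=s^2(1+O(s^2/r^2))$ and $r'/r=1+O(|z-z'|)$. By $(b)$, the contribution of $H$ is bounded.
\end{proof}

We have $\Gamma_0*((1-\chi(\cdot/T))U^{p_0})\le CT^{-k}\le C\lambda\e$, and $\mu_j\le C\lambda\e$. Hence Lemma \ref{l:kernel} gives
\begin{equation}\label{e:W}
\begin{gathered}
\mu_j^\theta Gf_j=U(Y_j)+O(\lambda\e),\qquad\mu_j^\theta\sum_{l\ne j}Gf_l=O(\e)\qquad\mbox{in }N_j,\\
W\le C\sqrt\e\,\varrho^{-\theta}\qquad\mbox{outside }\textstyle\bigcup_j N_j .
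\end{gathered}
\end{equation}
The next step is to solve the equation up to Lagrange multipliers. Let $\zeta_{ji}=\mu_j^{-\theta-2m}(\chi Z_i)(Y_j)$ for $1\le j\le M$ and $0\le i\le k$.

\begin{pro}\label{p:red}
There are a function $g$ and numbers $b_{ji}$, with $\|g\|+\max|b_{ji}|\le C\lambda\sqrt\e$, such that $f=f^0+g$ and $u=Gf$ satisfy
\begin{equation}\label{e:eq}
f=u_+^p+\sum_{j,i}b_{ji}\zeta_{ji}\qquad\mbox{in }\Omega_R .
\end{equation}
The numbers $b_{ji}$, and $u$ in $C^1_{loc}$, depend continuously on $(\alpha,\nu,\sigma)$.
\end{pro}

\begin{proof}
We claim that if $\|q\|<\infty$, the linear problem
\begin{equation}\label{e:lin}
g-pW^{p-1}Gg=q+\sum b_{ji}\zeta_{ji},\qquad\int g\,\zeta_{ji}\,dz=0\ \mbox{ for all }j,i,
\end{equation}
has a unique solution of finite norm, and that $\|g\|+\max|b_{ji}|\le C\|q\|$.

If the estimate fails, there is a sequence with $\e\to0$, $\|q\|\to0$ and $\|g\|+\max|b_{ji}|=1$. Choose any index $j$ for each term of the sequence. Along a subsequence, $b_{ji}\to b_i$ and $\mu_j^\theta Gg(\xi_j+\mu_jY)\to\Phi(Y)$ locally uniformly, where
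$$
(-\Delta)^m\Phi=p_0U^{p_0-1}\Phi+\sum b_i\chi Z_i\ \mbox{ in }\R^k,\qquad|\Phi|\le C\la Y\ra^{-\gamma/2}.
$$
Testing with $\chi(\cdot/L)Z_i$ and letting $L\to\infty$ gives $b_i=0$. By Liouville's theorem, $\Phi=\Gamma_0*(p_0U^{p_0-1}\Phi)$. The source is in $L^{2k/(k+2m)}$, so $\Phi\in\dot H^m$ and $\Phi$ is a combination of the $Z_i$. The constraints give $\int U^{p_0-1}\Phi\chi Z_i=0$, hence $\Phi=0$.

Since $j$ was arbitrary, $\max|b_{ji}|\to0$, and $\varrho^\theta Gg\to0$ uniformly on $\bigcup_j\{|Y_j|\le L\}$ for each $L$. Outside this set, $\varrho^{2m}W^{p-1}\le CL^{-2m}+o(1)$ by \eqref{e:W}. Thus $\|g\|\to0$, a contradiction.

For fixed parameters, $W=O(|X|^{-\gamma-1})$ at infinity, so $\varrho^{2m}W^{p-1}\to0$ there. Hence $g\mapsto W^{p-1}Gg$ is compact, and the Fredholm alternative completes the proof of the claim.

On $N_j$ we have $U(Y_j)\ge c\e$. By \eqref{e:W}, with $Y=Y_j$,
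$$
\frac{|W^p-f^0|}F\le C\la Y\ra^{\theta+2m}\Big(\e\la Y\ra^{-4m}+(1-\chi_j)\la Y\ra^{-k-2m}\Big)\le C\big(\e\lambda^{1-\gamma/2}+T^{\theta-k}\big)\le C\lambda\sqrt\e .
$$
Outside $\bigcup N_j$, $W^p/F\le C\e^{p/2}\le C\lambda\sqrt\e$. Also $W\le C\varrho^{-\theta}$ everywhere. Therefore the map
$$
\mathcal N(g)=(W+Gg)_+^p-W^p-pW^{p-1}Gg
$$
has Lipschitz constant $o(1)$ on any ball $\|g\|\le C\lambda\sqrt\e$. By the contraction principle, \eqref{e:lin} with $q=W^p-f^0+\mathcal N(g)$ has a unique solution in such a ball, and this gives \eqref{e:eq}.

Along a convergent sequence of parameters, a subsequence of these solutions converges locally, by interior estimates and \eqref{e:eq}. By dominated convergence, the limit is a solution in the same ball for the limit parameters. Uniqueness then gives continuity.
\end{proof}

For later use we note that
\begin{equation}\label{e:u}
\mu_j^\theta u=U(Y_j)+O\big(\sqrt\e\la Y_j\ra^{-\theta}\big)\ \mbox{ in }N_j,\qquad|u|\le C\sqrt\e\,\varrho^{-\theta}\ \mbox{ outside }\textstyle\bigcup_j N_j .
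\end{equation}
We first compute the multipliers associated with dilations.

\begin{pro}\label{p:scale}
For $1\le j\le M$ we have $\ b_{j0}\int\chi Z_0^2=c_2\,\e\big(A_j+O(\sigma_0^2)+o(1)\big)$.
\end{pro}

\begin{proof}
We use the variable $Y=Y_j$ on the support of $\chi_j$, and write $\tilde u=\mu_j^\theta u$ and $\tilde g=\mu_j^{\theta+2m}g$.

Given $L$, by \eqref{e:far} and Lemma \ref{l:kernel}$(a)$ there is $J$ such that the indices $|l-j|>J$ contribute $O(\e L^{-\theta})$ to $\mu_j^\theta\sum_{l\ne j}Gf_l$. Each of the other indices contributes $(c_0+o(1))\mu_j^\theta\mu_l^{\gamma-\theta}|\xi_l-\xi_j|^{-\gamma}$, by \eqref{e:mass} and Lemma \ref{l:kernel}$(c)$. Using \eqref{e:close} and \eqref{e:decay}, and letting $L,J\to\infty$ after $\e\to0$, we get
$$
\mu_j^\theta\sum_{l\ne j}Gf_l=\beta+O(\sigma_0^2\e)+o(\e),\qquad\beta=c_0\lambda^\gamma(A_j+1).
$$
Let $\Phi=\Gamma_0*(\chi_j\tilde g)$. Split $g=\chi_jg+(1-\chi_j)g$ and apply parts $(c)$ and $(a)$ of Lemma \ref{l:kernel} to the two pieces. This gives $|\mu_j^\theta Gg-\Phi|\le C\|g\|(\mu_j+T^{-\theta})$, which is $o(\e)$ because $\|g\|T^{-\theta}\le C\e\lambda^{1-\theta/k}$. Hence
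$$
\tilde u=U+\Phi+\beta+O(\sigma_0^2\e)+o(\e),\qquad|\tilde u-U|\le C\big(\e+\lambda\sqrt\e\la Y\ra^{-\theta}\big)\le CU .
$$
Multiply \eqref{e:eq} by $\chi_jZ_0$, integrate, and expand $\tilde u_+^p$ around $U$. Since $|Z_0|\le CU$, the quadratic remainder is at most
$$
C\int\chi_jU^{p-1}(\tilde u-U)^2\le C(\e^2T^{\gamma-2}+\lambda^2\e)=o(\e).
$$
Replacing $p$ by $p_0$ in the linear term also costs $o(\e)$. Therefore, up to $O(\sigma_0^2\e)+o(\e)$,
$$
b_{j0}\int\chi Z_0^2=\int\chi_j(\chi_jU^{p_0}-U^p)Z_0+\int\chi_j(\tilde g-p_0U^{p_0-1}\Phi)Z_0-\beta p_0\int\chi_jU^{p_0-1}Z_0 .
$$
We have $\Gamma_0*(\chi_jp_0U^{p_0-1}Z_0)=Z_0+O(T^{-k})$, so the middle term is $O(\|g\|T^{\gamma-\theta-k})=o(\e)$. In the other two terms the cutoffs can be removed at a cost of $o(\e)$. Integration by parts gives
$$
\int U^{p_0}Z_0=0,\qquad\int U^pZ_0=\frac{m\e}{k-\e}\int U^{p+1}=c_2\e+o(\e),\qquad p_0\int U^{p_0-1}Z_0=-\frac\gamma2c_1 .
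$$
Since $\frac\gamma2c_0c_1\lambda^\gamma=c_2\e$, the result follows.
\end{proof}

We do not compute the other multipliers one by one, because the force on a single bubble is a small difference of large terms. We compute instead the total force and torque on the first $j$ bubbles. For $1\le j<M$ let
$$
\omega_j=\{r<s_j,\ |y-h(r)|<1\}.
$$
Given an infinitesimal rigid motion $v=(v^r,v^y)$ of $\R^k$, put $V(X)=(v^r(z)\,x/r,\ v^y(z))$ and
$$
P_j(v)=\int_{\omega_j}(f-u_+^p)\,V\cdot\nabla u\,dX .
$$

\begin{pro}\label{p:balance}
Let $1\le j<M$.

$(a)$ If $v$ is a constant unit vector, then
$$
P_j(v)=2\pi c_2\,jE_j\big(v^rB_j+v^y\cdot(\mathcal T\sigma)_j+O(\sigma_0^2)+o(1)\big).
$$

$(b)$ If $v=\big((y-h_j)\cdot\mathbf e,\,-(r-r_j)\mathbf e\big)$, where $\mathbf e\in\R^{n-2}$ is a unit vector, then
$$
P_j(v)=-2\pi c_2\sum_{l\le j}E_l\,(h_l-h_j)\cdot\mathbf e+o(1)\sum_{l\le j}E_l|h_l-h_j|+O(j^{1/2}).
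$$
\end{pro}

\begin{proof}
A prime denotes evaluation at $X'$. Write $u=\Gamma*f-Hf$, and use the oddness of $\nabla\Gamma$ and the identity ${\rm div}\,V=v^r/r$. This gives $P_j=P^1+P^2-P^3$, where
\begin{align*}
P^1&=\int_{\omega_j}\int_{\omega_j^c}ff'\,V\cdot\nabla\Gamma(X-X')\,dX'dX,\\
P^2&=\frac12\int_{\omega_j}\int_{\omega_j}ff'\,(V-V')\cdot\nabla\Gamma(X-X')\,dX'dX+\int_{\omega_j}\frac{u_+^{p+1}}{p+1}\,\frac{v^r}r\,dX,\\
P^3&=\int_{\partial\omega_j}\frac{u_+^{p+1}}{p+1}\,V\cdot\mathbf n+\int_{\omega_j}f\,V\cdot\nabla Hf\,dX .
\end{align*}
The axis $r=0$ does not contribute, since it has codimension two and $V$ is bounded.

\emph{Step 1: the terms $P^1$ and $P^3$.} Let $\delta=\min\{1,a_j+d_j\}$. On the face $r=s_j$ we have $a_j+d_j\le Cd_l$ for every $l$, and on the rest of $\partial\omega_j$ we have $\varrho\ge c$. Thus $\varrho\ge c\delta$ on $\partial\omega_j$, and $\varrho+\dist(\cdot,\partial\omega_j)\ge c\delta$ in $\omega_j$. Put $\bar f=f^0+\sqrt\e F$, so that $|f|\le C\bar f$ and $|g|\le C\lambda\bar f$. By Lemma \ref{l:kernel}$(a)$, for $X\in\omega_j$ and $s\ge0$,
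\begin{equation}\label{e:c1}
\int_{\omega_j^c\setminus B(X,s)}|\nabla\Gamma(X-X')|\,\bar f'\,dX'\le C\sqrt\e\,(s+\delta(X))^{-\theta-1}.
\end{equation}
For $\rho\le1$, the set $\{d_j<\rho\}$ is covered by $Cr_j/\rho$ balls of radius $\rho$, and $\omega_j$ is covered by $Cr_j^2$ unit balls. On each $N_l$ the function $\delta$ is comparable to a constant, so \eqref{e:mass} allows us to replace $f^0$ by $\sqrt\e F$ in the next two integrals. Summing over dyadic $\rho$, we obtain for $a_j\le s\le1$
\begin{equation}\label{e:c2}
\int_{\omega_j}\frac{\bar f\,dX}{(s+\delta)^{\theta+1}}\le C\sqrt\e\,(r_js^{\e-1}+r_j^2),\qquad
\int_{\omega_j}\frac{\bar f\,dX}{\delta^{\theta}}\le C\sqrt\e\,(r_j|\log a_j|+r_j^2).
\end{equation}
Since $(p+1)\theta=k-\e$, \eqref{e:u} gives $u_+^{p+1}\le C\e^{(p+1)/2}\delta^{\e-k}$ on $\partial\omega_j$. By Lemma \ref{l:kernel}$(a)$, $(b)$ and \eqref{e:mass}, $|\nabla Hf|\le C\sqrt\e$ in $\omega_j$.

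In case $(b)$ we have $|V|\le d_j\le Cr_j\delta$ in $\omega_j$. These estimates and \eqref{e:sizes} give
$$
|P^1|+|P^3|\le C\e\,r_j(r_j|\log a_j|+r_j^2)\le Cj^{1/2}.
$$

In case $(a)$, note that $\e r_ja_j^{\e-1}\approx jE_j$ and $\e r_j^2=o(jE_j)$. Hence
$$
|P^3|\le C\e^{(p+1)/2}(r_ja_j^{\e-1}+r_j^2)+C\e r_j^2=o(jE_j).
$$
By \eqref{e:c1} and \eqref{e:c2}, the terms of $P^1$ which contain $g$ are $O(\lambda jE_j)$. By the same estimates with $s=La_j$, and by \eqref{e:far}, there is $J=J(L)$ such that the terms $f_if_l'$ with $l-i>J$ contribute $(O(L^{-1/2})+o(1))jE_j$. For each remaining pair $i\le j<l$, Lemma \ref{l:kernel}$(c)$, \eqref{e:mass} and \eqref{e:close} give the contribution
$$
2\pi r_j\,\gamma c_0c_1(\mu_i\mu_l)^{\gamma-\theta}\,\frac{v\cdot(\xi_l-\xi_i)+o(a_j)}{|\xi_l-\xi_i|^{\gamma+2}}
=2\pi c_2E_j\frac{I_{il}}{t_{il}}\big(v\cdot(1,\sigma_{il})+O(\sigma_0^2)+o(1)\big).
$$
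Letting $L,J\to\infty$ after $\e\to0$ and using \eqref{e:decay}, we find
$$
P^1=2\pi c_2\,jE_j\big(v^r(B_j+1)+v^y\cdot(\mathcal T\sigma)_j+O(\sigma_0^2)+o(1)\big).
$$

\emph{Step 2: the term $P^2$.} Let $\kappa=|\nabla v^r|$, which is $0$ in case $(a)$ and $1$ in case $(b)$. In view of Step 1 and \eqref{e:sizes}, it remains to prove that
\begin{equation}\label{e:hoop}
P^2=-2\pi c_2\sum_{l\le j}E_lv^r(\xi_l)+o(1)\sum_{l\le j}E_l|v^r(\xi_l)|+O(\kappa j^{1/2}).
\end{equation}
Since $(v-v')\cdot(z-z')=0$, we have
$$
(V-V')\cdot(X-X')=(1-\cos\vartheta)\big(v^r(z)r'+v^r(z')r\big).
$$
By \eqref{e:angle}, $|X-X'|^2\ge\frac12(1-\cos\vartheta)(r+r')^2$. Therefore
\begin{equation}\label{e:strain}
|(V-V')\cdot\nabla\Gamma(X-X')|\le C\Big(\frac{|v^r(z)|}r+\frac{|v^r(z')|}{r'}\Big)\Gamma(X-X').
\end{equation}
In $P^2$, replace $ff'$ by $\sum_lf_lf_l'$, and $u_+^{p+1}$ by $\sum_l\mu_l^{\e-k}U^{p_0+1}(Y_l)1_{N_l}$. By \eqref{e:strain} and symmetry, the error is at most $C\int_{\omega_j}\mathcal E|v^r|\,dz$, where
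$$
\mathcal E=|g|\,\Gamma*|f|+\sum_lf_l\,\Gamma*(|g|+f^0-f_l)+\Big|u_+^{p+1}-\sum_l\mu_l^{\e-k}U^{p_0+1}(Y_l)1_{N_l}\Big| .
$$
Lemma \ref{l:kernel} and \eqref{e:u} give
$$
\mathcal E\le C\varrho^{\e-k}\Big(\e+\sqrt\e\sum_l\la Y_l\ra^{-1}1_{N_l}\Big).
$$
On the set $\Sigma_l=\omega_j\cap\{s_{l-1}<r<s_l\}$, $l\le j$, we have
$$
\varrho\ge c\big(\mu_l+|r-r_l|+|y-h(r)|\big),\qquad|v^r|\le|v^r(\xi_l)|+C\kappa(a_l+\varrho).
$$
Integrating first in $y$, we get
$$
\int_{\Sigma_l}\varrho^{\e-k}dz\le CE_l|\log\e|,\qquad\int_{\Sigma_l}\varrho^{1+\e-k}dz\le C(s_l-s_{l-1})|\log\mu_l| .
$$
Also $\int_{N_l}\varrho^{\e-k}\la Y_l\ra^{-1}dz\le CE_l$, $\sum_{l\le j}a_l\le Cr_j$, and $\e|\log\mu_l|\le C(1+\log j)$. So the error is at most
$$
C\sqrt\e\sum_{l\le j}E_l|v^r(\xi_l)|+C\kappa r_j(1+\log j),
$$
as allowed in \eqref{e:hoop}.

In the $l$-th remaining term we may replace $v^r$ by the constant $v^r(\xi_l)$, at a cost of $O(\kappa a_lE_l)$. Use the variables $Y_l$, $Y_l'$ and $s=r_l\vartheta/\mu_l$, and the identity $\int_\R s\,\partial_s\Gamma(z,s)\,ds=-\Gamma_0(z)$. By dominated convergence, this term equals
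$$
2\pi E_lv^r(\xi_l)\Big(-\frac12\int U^{p_0}\,\Gamma_0*U^{p_0}+\frac1{p_0+1}\int U^{p_0+1}+o(1)\Big).
$$
Since $\frac12-\frac1{p_0+1}=\frac mk$, the bracket is $-c_2+o(1)$. This proves \eqref{e:hoop}.
\end{proof}

We can now choose the parameters.

\begin{pro}\label{p:finite}
There are $\sigma_0,\e_0>0$, depending only on $n$ and $m$, such that for $0<\e<\e_0$ and every $M\ge3$ one can choose $(\alpha,\nu,\sigma)$ so that $b_{ji}=0$ for all $j<M$ and all $i$. For this choice, $R\le C$.
\end{pro}

\begin{proof}
On $\mathcal Q=Q\times\{\max|\sigma_j|\le\sigma_0\}$ consider the continuous map $\mathcal F$ with components
$$
\frac{b_{j0}\int\chi Z_0^2}{c_2\e}\quad(j\le M),\qquad\frac{P_j(v)}{2\pi c_2jE_j}\quad(j<M,\ v\mbox{ in the canonical basis of }\R^k).
$$
By Propositions \ref{p:scale} and \ref{p:balance}$(a)$, each component differs from the corresponding one of $(A,B,\mathcal T\sigma)$ by $O(\sigma_0^2)+o(1)$. At a zero of the linear homotopy between these two maps, all the components of $(A,B,\mathcal T\sigma)$ are therefore $O(\sigma_0^2)+o(1)$. Fix $\sigma_0$ small, and then take $\e$ small. By Proposition \ref{p:chain} and Lemma \ref{l:slope}, such a zero is interior to $\mathcal Q$.

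By Lemma \ref{l:slope} again, $\mathcal T$ is the product of a positive diagonal matrix and a positive definite one. It can thus be deformed to the identity through invertible matrices, continuously in $(\alpha,\nu)$. Hence $\mathcal F$ has degree $\pm1$, and it has a zero.

At this zero, $b_{l0}=0$ for all $l$. By \eqref{e:eq}, for $j<M$ and every constant $v$,
$$
\sum_{l\le j}\sum_{i=1}^kb_{li}\int\zeta_{li}\,v\cdot\nabla_zu\,dX=0 .
$$
By \eqref{e:u} and an integration by parts, the $k\times k$ matrix $\big(\int\zeta_{li}\,\partial_{z_{i'}}u\,dX\big)$ is a positive multiple of ${\rm Id}+o(1)$. Induction on $j$ gives $b_{ji}=0$ for $j<M$.

It follows that $f=u_+^p$ in $\omega_j$ for $j<M$, so the torques in Proposition \ref{p:balance}$(b)$ vanish as well. Put $\bar E_j=\sum_{l\le j}E_l$ and $\bar h_j=\bar E_j^{-1}\sum_{l\le j}E_lh_l$. Using \eqref{e:sizes}, we obtain
\begin{equation}\label{e:torque}
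|h_j-\bar h_j|\le\frac{o(1)}{\bar E_j}\sum_{l\le j}E_l|h_l-h_j|+Cj^{-1/4}\qquad(j<M).
\end{equation}
Let $\tau=\max_{j<M}j^{1/4}|h_j-\bar h_j|$. For $2\le j<M$,
$$
|\bar h_j-\bar h_{j-1}|=\frac{E_j}{\bar E_{j-1}}\,|h_j-\bar h_j|\le C\tau j^{-5/4}.
$$
Hence $|h_l-h_j|\le C\tau l^{-1/4}$ for $l\le j<M$. Insert this in \eqref{e:torque} and use $E_l\le C(j/l)^\e E_j$. We get $\tau\le o(1)\tau+C$, so $\tau\le C$. Since $h_1=0$ and $|h_M-h_{M-1}|\le C\e$, we conclude that $R\le C$.
\end{proof}

It remains to let the number of bubbles tend to infinity.

\begin{proof}[\bf Proof of Theorem \ref{t:1}]
Let $\bar p(n,m)$ be the exponent corresponding to $\e_0$, and fix $\e\in(0,\e_0)$. For each $M$, take the functions given by Proposition \ref{p:finite}, and set
$$
u^M(X)=R^\theta u(RX),\qquad f^M(X)=R^{\theta+2m}f(RX).
$$
These are defined in the fixed domain $\Omega=\R^2\times D$, and $u^M=G_\Omega f^M$, where $G_\Omega$ is the Navier Green operator of $\Omega$. Along a subsequence, $R$ converges to a finite limit, and so do $r_j$, $h_j$ and $\mu_j$ for each $j$. The limit of each $\mu_j$ is positive.

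Since $r_j\ge j^{2\e/K}$, a bounded set meets only a bounded number of the sets $N_j$. On such a set, $f^M=(u^M)_+^p$ for large $M$, and $f^M$ is bounded independently of $M$. Moreover $|f|\le CF$, so Lemma \ref{l:kernel}$(a)$ gives
\begin{equation}\label{e:tail}
\int_{|X'-X|\ge s}\Gamma(X-X')\,|f^M(X')|\,dX'\le Cs^{-\theta}.
\end{equation}
Hence the functions $(-\Delta)^iu^M$, $0\le i<m$, which are iterated Green potentials of $f^M$, are locally bounded in $\overline\Omega$, uniformly in $M$. They vanish on $\partial\Omega$. By local estimates for the Dirichlet Laplacian, along a further subsequence they converge in $C^1_{loc}(\overline\Omega)$.

Let $u$ be the limit of $u^M$. By \eqref{e:tail}, $u=G_\Omega(u_+^p)$. The estimates \eqref{e:u} pass to the limit and give \eqref{e:main}, where $r_j,h_j,\mu_j$ now denote the limits of $r_j/R$, $h_j/R$, $\mu_j/R$. In particular $u\not\equiv0$, so $u>0$ in $\Omega$. By Schauder estimates, $u$ is a classical solution of $(P)$.

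Finally, $|h_j|\le1$, so $h_j\in\frac12B$. For fixed $\e$, the number $\mu_j$ is comparable to $r_j/j$. By \eqref{e:sizes}, it tends to zero and is bounded below by a multiple of a negative power of $1+r_j$.
\end{proof}

\section{Proof of Theorem \ref{t:2}}

Apply Theorem \ref{t:1} in dimension $k+1\ge2m+4$, with $D=\R^{k-1}_+$ and any ball $B\subset D$. This gives a solution $u$ in $\R^2\times D=\R^{k+1}_+$.

The circles $S_j$ lie at bounded distance from the boundary. By \eqref{e:main}, $u\le C\dist(\cdot,\partial\R^{k+1}_+)^{-\theta}$ when this distance is large. Next, for each point $(x,y)$ and each $j$, either $\dist((x,y),S_j)\ge1$ or $r_j\le|x|+1$. In the second case, $\mu_j\ge C^{-1}(2+|x|)^{-C}$. By \eqref{e:main} again, $u$ has at most polynomial growth.

If $k+1<n$, we extend $u$ to $\R^n_+$ as a function independent of $n-k-1$ tangential variables. The last two assertions of the theorem are the cases $k=n-1$ with $m=1$ and $m=2$. \qed

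\section{Proof of Theorem \ref{t:3}}

Both domains have the form $\R^2\times D$, with $D$ symmetric about $\{x_n=0\}$. Choose a ball $B\subset D\cap\{x_n>0\}$, and let $u$ be the solution given by Theorem \ref{t:1}. By the first inequality in \eqref{e:main}, $u$ is unbounded in $\{x_n>0\}$. All the circles $S_j$ lie in $\R^2\times\frac12B$, so by the second inequality $u$ is bounded in $\{x_n<0\}$. Hence $u$ is not even in $x_n$. \qed

\begin{thebibliography}{99}\small

\bibitem{ACP} N. Ackermann, M. Clapp and A. Pistoia, \emph{Boundary clustered layers near the higher critical exponents}, J. Differential Equations 254 (2013), 4168--4193.

\bibitem{BWW} T. Bartsch, T. Weth and M. Willem, \emph{A Sobolev inequality with remainder term and critical equations on domains with topology for the polyharmonic operator}, Calc. Var. Partial Differential Equations 18 (2003), 253--268.

\bibitem{BE} M. Ben Ayed and K. El Mehdi, \emph{On a biharmonic equation involving nearly critical exponent}, arXiv:math/0401061.

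\bibitem{BCN} H. Berestycki, L. Caffarelli and L. Nirenberg, \emph{Further qualitative properties for elliptic equations in unbounded domains}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 25 (1997), 69--94.

\bibitem{CFL} W. Chen, Y. Fang and C. Li, \emph{Super poly-harmonic property of solutions for Navier boundary problems on a half space}, J. Funct. Anal. 265 (2013), 1522--1555.

\bibitem{CLZ} Z. Chen, C.-S. Lin and W. Zou, \emph{Monotonicity and nonexistence results to cooperative systems in the half space}, J. Funct. Anal. 266 (2014), 1088--1105.

\bibitem{Da} E. N. Dancer, \emph{Some notes on the method of moving planes}, Bull. Austral. Math. Soc. 46 (1992), 425--434.

\bibitem{DFM} M. del Pino, P. Felmer and M. Musso, \emph{Two-bubble solutions in the super-critical Bahri--Coron's problem}, Calc. Var. Partial Differential Equations 16 (2003), 113--145.

\bibitem{DMP} M. del Pino, M. Musso and F. Pacard, \emph{Bubbling along boundary geodesics near the second critical exponent}, J. Eur. Math. Soc. 12 (2010), 1553--1605.

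\bibitem{DFP} L. Dupaigne, A. Farina and T. Petitt, \emph{Liouville-type theorems for the Lane--Emden equation in the half-space and cones}, J. Funct. Anal. 284 (2023), 109906.

\bibitem{DSS} L. Dupaigne, B. Sirakov and Ph. Souplet, \emph{A Liouville-type theorem for the Lane--Emden equation in a half-space}, Int. Math. Res. Not. (2022), 9024--9043.

\bibitem{Fa} A. Farina, \emph{On the classification of solutions of the Lane--Emden equation on unbounded domains of $\R^N$}, J. Math. Pures Appl. 87 (2007), 537--561.

\bibitem{FS} A. Farina and B. Sciunzi, \emph{Qualitative properties and classification of nonnegative solutions to $-\Delta u=f(u)$ in unbounded domains when $f(0)<0$}, Rev. Mat. Iberoam. 32 (2016), 1311--1330.

\bibitem{GS} B. Gidas and J. Spruck, \emph{A priori bounds for positive solutions of nonlinear elliptic equations}, Comm. Partial Differential Equations 6 (1981), 883--901.

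\bibitem{GHPY} Y. Guo, Y. Hu, S. Peng and T. Yuan, \emph{Classification of positive solutions to the critical Lane--Emden system}, arXiv:2610.27875.

\bibitem{Ja} S. Jaffard, \emph{Propri\'et\'es des matrices ``bien localis\'ees'' pr\`es de leur diagonale et quelques applications}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990), 461--476.

\bibitem{KKS} N. Korevaar, R. Kusner and B. Solomon, \emph{The structure of complete embedded surfaces with constant mean curvature}, J. Differential Geom. 30 (1989), 465--503.

\bibitem{Le} P. Le, \emph{The polyharmonic H\'enon--Lane--Emden conjecture}, arXiv:2611.02448.

\bibitem{LWX} Y. Y. Li, J. Wei and H. Xu, \emph{Multi-bump solutions of $-\Delta u=K(x)u^{\frac{n+2}{n-2}}$ on lattices in $\R^n$}, J. Reine Angew. Math. 743 (2018), 163--211.

\bibitem{Ma} A. Malchiodi, \emph{Some new entire solutions of semilinear elliptic equations on $\R^n$}, Adv. Math. 221 (2009), 1843--1909.

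\bibitem{OA} OpenAI, \emph{The subcritical H\'enon--Lane--Emden conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem{Re} O. Rey, \emph{The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent}, J. Funct. Anal. 89 (1990), 1--52.

\bibitem{Si} B. Sirakov, \emph{Existence results and a priori bounds for higher order elliptic equations and systems}, J. Math. Pures Appl. 89 (2008), 114--133.

\bibitem{WY} J. Wei and S. Yan, \emph{Infinitely many positive solutions for an elliptic problem with critical or supercritical growth}, J. Math. Pures Appl. 96 (2011), 307--333.

\end{thebibliography}

\end{document}
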